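# Bauer, Poulsen, or neither: invariant measures of arbitrary permutation groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Austin proved that the cube-exchangeable laws form the Poulsen simplex. We characterize the Poulsen property and the Bauer property for every group action on a countable set. We then prove a trichotomy for closed permutation groups. On orbits of sufficiently long tuples, the simplex of invariant laws is Bauer if the group has property (T), Poulsen if it fails property (FH), and neither otherwise. The third case occurs. In particular, (FH) does not imply (T) for non-archimedean Polish groups.

## 1. Introduction

Let a group $G$ act on a nonempty countable set $S$. Throughout, $K$ is a compact metrizable space with at least two points, and $G$ acts on $K^S$ by $(gx)_s=x_{g^{-1}s}$. The invariant probability measures form a metrizable Choquet simplex $M_G(K^S)$, whose extreme points are the ergodic measures. The simplex is *Bauer* if these form a closed set, and *Poulsen* if they are dense.

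Replacing $G$ by the closure of its image in $\mathrm{Sym}(S)$ does not change the simplex. The closed groups that arise are the *non-archimedean Polish groups*.

A topological group has *property (T)* if there are a compact set $Q$ and $\varepsilon>0$ such that $\max_{q\in Q}\|\pi(q)\xi-\xi\|\ge\varepsilon\|\xi\|$ for every vector $\xi$ of every continuous unitary representation $\pi$ without nonzero invariant vectors. It has *property (FH)* if every continuous affine isometric action on a real Hilbert space has a fixed point. Property (T) always implies (FH), and the converse holds for $\sigma$-compact locally compact groups (Delorme and Guichardet; see [BHV]).

### Known results

- Glasner and Weiss [GW] proved that, for a countable group $G$, the simplex $M_G(\{0,1\}^G)$ is Bauer if $G$ has (T) and Poulsen otherwise.
- Austin [Aus], motivated by a problem of Aldous [Ald], proved that the simplex is Poulsen for the isometries of the cube $\mathbb F_2^{\oplus\mathbb N}$. In [Aus, §5.4] he asked for a general condition giving the Poulsen property, and for a condition related to his "distant multiple transitivity" that is equivalent to the Bauer property. He also asked whether the simplex can be neither.
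- Evans and Tsankov [ET] observed that (T) implies the Bauer property for all topological groups, and proved (T) for closed oligomorphic groups.
- The strongest previous result is due to Ibarlucía [Iba]. Suppose that $G\le\mathrm{Sym}(S)$ is closed and transitive, and that a point stabilizer has relative property (T) in $G$. Then $M_G(K^S)$ is Bauer if $G$ has (T) and Poulsen otherwise.

Ibarlucía presents his theorem as a partial answer to Austin's questions. He also records as open whether (FH) implies (T) for non-archimedean Polish groups. Pestov [Pes] had separated these two properties using connected Polish groups.

### New results

The first two theorems have no hypothesis on the action. Fix $o\in S$. A *Hilbert kernel* is a function $\psi(s,t)=\|b(s)-b(t)\|^2$, where $b$ maps $S$ into a real Hilbert space.

**Theorem A.** *For any action of a group $G$ on $S$, the following are equivalent.*

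1. *$M_G(K^S)$ is the Poulsen simplex.*
2. *For some two distinct constant configurations $\mathbf a,\mathbf a'$, the measure $\frac12(\delta_{\mathbf a}+\delta_{\mathbf a'})$ is a limit of ergodic measures.*
3. *There is a $G$-invariant Hilbert kernel $\psi$ with $\sup_g\psi(o,go)=\infty$.*

*Given such a $\psi$, the $\psi$-mixing measures are dense. These are the invariant $\mu$ such that $\mu(f\cdot gh)\to\mu(f)\mu(h)$ as $\psi(o,go)\to\infty$, for all $f,h\in C(K^S)$.*

Hamming distance is a Hilbert kernel, so this gives Austin's theorem with "ergodic" strengthened to "mixing". It also applies, for example, to every action with unbounded orbits on a countable tree, whatever the stabilizers.

For finite $F\subset S$, define $m_F(x)=\prod_{s\in F}x_s$ on $\{0,1\}^S$. Let $\mathcal D$ be the real span of all differences $m_F-m_{gF}$.

**Theorem B.** *For any action of a group $G$ on $S$, the following are equivalent.*

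1. *$M_G(K^S)$ is Bauer.*
2. *$M_G(\{0,1\}^S)$ is Bauer.*
3. *For every finite $F\subset S$ and $\varepsilon>0$ there is a finitely supported probability measure $p$ on $G$ such that, in the uniform norm,*
$$\operatorname{dist}\Big(\sum_g p(g)\,(m_{F\cup gF}-m_{F\cup hgF}),\ \mathcal D\Big)\le\varepsilon\qquad\text{for all }h\in G.$$

Distant multiple transitivity makes the sets $F\cup gF$ lie in a single orbit for most $g$. Condition 3 is an averaged, approximate form of this.

The main result extends the Glasner–Weiss theorem to all closed permutation groups.

**Theorem C.** *Let $G$ be a non-archimedean Polish group.*

1. *$G$ has (T) if and only if $M_G(K^{G/V})$ is Bauer for every open subgroup $V$.*
2. *$G$ has (FH) if and only if $M_G(K^{G/V})$ is Poulsen for no open subgroup $V$.*
3. *There is an open subgroup $V_0$ such that, for all open $V\le V_0$ and all $K$,*
$$M_G(K^{G/V})\ \text{ is }\ \begin{cases}\text{Bauer}&\text{if }G\text{ has (T)},\\ \text{Poulsen}&\text{if }G\text{ fails (FH)},\\ \text{neither}&\text{if }G\text{ has (FH) but not (T)}.\end{cases}$$

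For closed $G\le \mathrm{Sym}(S)$, part 3 applies to the orbit of every finite tuple containing a certain finite subset of $S$. The passage to tuples cannot be omitted (Section 7).

**Theorem D.** *There is a countable, locally finite, transitive group $\Gamma\le\mathrm{Sym}(S)$ with the following properties.*

1. *$M_\Gamma(K^O)$ is neither Bauer nor Poulsen, for $O=S$ and for every orbit $O\subset S^n$, $n\ge1$.*
2. *The closure $G$ of $\Gamma$ fails (T), yet every continuous isometric action of $G$ on a metric space has bounded orbits. In particular, $G$ has (FH).*

Theorems A, B and D answer Austin's three questions. Theorem D also answers, negatively, the question recorded in [Iba].

## 2. Preliminaries

Write $\mathrm{Prob}_f(C)$ for the finitely supported probability measures on a set $C$. For a unitary representation $\pi$, put $\pi(p)=\sum_gp(g)\pi(g)$, and let $P_V$ be the projection onto the vectors fixed by a subgroup $V$. We use the following standard facts; see [BHV] for the last two.

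- (Alaoglu–Birkhoff.) $P_V\xi$ is the point of least norm in the closed convex hull of $\pi(V)\xi$.
- (Schoenberg.) If $\psi$ is a Hilbert kernel and $t>0$, then $e^{-t\psi}$ is positive definite.
- A group of isometries of a Hilbert space with a bounded orbit has a fixed point.

We also need a standard form of the minimax theorem.

**Lemma 2.1.** *Let $\mathcal C$ be a convex set and $X$ a compact convex set. Let $\Phi:\mathcal C\times X\to\mathbb R$ be convex in the first variable, and continuous and affine in the second. If $\inf_c\Phi(c,x)<a$ for every $x$, then some $c$ satisfies $\Phi(c,x)<a$ for every $x$.*

*Proof.* Finitely many open sets $\{x:\Phi(c_i,x)<a\}$, $i\le n$, cover $X$. The compact convex set $\{(\Phi(c_i,x))_i:x\in X\}$ therefore misses $[a,\infty)^n$. Separation gives a probability vector $\lambda$ with $\sum_i\lambda_i\Phi(c_i,x)<a$ for all $x$. Take $c=\sum_i\lambda_ic_i$. ∎

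Now let $G$ act by homeomorphisms on a compact metrizable space $X$. A countable subgroup with dense image in the image of $G$ in $\mathrm{Homeo}(X)$ has the same invariant measures and invariant $L^2$ functions. So the usual ergodic decomposition theorem applies.

For real $f\in C(X)$, put $(gf)(x)=f(g^{-1}x)$ and $pf=\sum_gp(g)\,gf$. For $\mu\in M_G(X)$, let $P_\mu$ be the projection onto the invariant functions in $L^2(\mu)$. Call $f$ *uniformly averageable* if
$$\inf_{p\in\mathrm{Prob}_f(G)}\ \sup_{\mu\in M_G(X)}\|pf-P_\mu f\|_{L^2(\mu)}=0.$$
Since $P_\mu(pf)=P_\mu f$, the norm here is the distance from $pf$ to the invariant functions, and
$$\|pf-P_\mu f\|^2=\mu\big((pf)^2\big)-\|P_\mu f\|^2. \tag{1}$$
Consequently, **if $f$ is uniformly averageable, then $\mu\mapsto\|P_\mu f\|^2$ is continuous**, being a uniform limit of continuous functions.

**Lemma 2.2.** *Suppose that $M_G(X)\neq\emptyset$. The following are equivalent.*

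- *(a) $M_G(X)$ is Bauer.*
- *(b) Every $f\in C(X)$ is uniformly averageable.*
- *(c) The map $\mu\mapsto\|P_\mu f\|^2$ is continuous for all $f$ in some set with dense span in $C(X)$.*

*Proof.* We have just seen that (b) implies (c). A measure $\mu$ is ergodic exactly when $\|P_\mu f\|^2=\mu(f)^2$ for all $f$ in a set with dense span. So (c) implies (a).

Assume (a), and let $E$ be the compact set of ergodic measures. For $\tau\in\mathrm{Prob}(E)$ put
$$\Phi(p,\tau)=\int_E\Big(\nu\big((pf)^2\big)-\nu(f)^2\Big)\,d\tau(\nu).$$
This is convex in $p$, and continuous and affine in $\tau$. By (1) and the ergodic decomposition theorem, it equals $\|pf-P_\mu f\|^2$, where $\mu$ is the barycentre of $\tau$. Its infimum over $p$ is therefore zero. Every invariant measure is such a barycentre, so Lemma 2.1 gives (b). ∎

**Lemma 2.3.** *Suppose that $M_G(X)$ is Bauer.*

- *(a) If $Y\subset X$ is closed and invariant, then $M_G(Y)$ is Bauer or empty.*
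- *(b) If a continuous equivariant map $X\to Z$ sends $M_G(X)$ onto $M_G(Z)$, then $M_G(Z)$ is Bauer.*

*Proof.* In (a), $M_G(Y)$ is a closed face. In (b), images of ergodic measures are ergodic. Conversely, the fibre over an ergodic measure is a nonempty closed face, so it contains an ergodic measure. Thus the ergodic measures on $Z$ form a continuous image of a compact set. ∎

## 3. Proof of Theorem A

The summation in the next step is the device behind Guichardet's theorem. The use of Gaussian signs goes back to Connes and Weiss [CW], and random splicing of configurations appears in [GW] and [Aus]. The mixing conclusion is analogous to Hjorth's theorem for groups with the Haagerup property [Hjo].

The implication 1 ⇒ 2 is trivial.

**2 ⇒ 3.** Let $\mu_n\to\frac12(\delta_{\mathbf a}+\delta_{\mathbf a'})$ with $\mu_n$ ergodic. Choose a continuous $u:K\to[0,1]$ with $u(a)=0$ and $u(a')=1$, and put $u_s(x)=u(x_s)$. The invariant Hilbert kernels
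$$\psi_n(s,t)=\|u_s-u_t\|^2_{L^2(\mu_n)}$$
tend to zero pointwise. By ergodicity, the constant $\mu_n(u_o)$ lies in the closed convex hull of $\{u_{go}:g\in G\}$. Hence
$$\sup_g\psi_n(o,go)\ge\mathrm{Var}_{\mu_n}(u_o)\longrightarrow\tfrac14 .$$

Enumerate $S$, and pass to a subsequence so that $\psi_n(o,s)\le n^{-3}$ for the first $n$ points $s$. Then
$$b(s)=\big(\sqrt n\,(u_s-u_o)\big)_n\in\bigoplus_nL^2(\mu_n)$$
is well defined, and its kernel $\psi=\sum_nn\psi_n$ satisfies 3.

**3 ⇒ 1, and density of mixing measures.** The mixing relation extends to $L^2$ by approximation. Applying it to an invariant function shows that $\psi$-mixing measures are ergodic. It therefore suffices to approximate a given $\mu\in M_G(K^S)$ by $\psi$-mixing measures.

Fix $\varepsilon>0$. Let $Z^1,Z^2,\dots$ be independent centred Gaussian fields on $S$, where $Z^j$ has covariance $\exp(-\varepsilon4^{-j}\psi)$. Then
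$$\mathbb P(\operatorname{sgn}Z_s^j\ne\operatorname{sgn}Z^j_t)=\frac1\pi\arccos e^{-\varepsilon4^{-j}\psi(s,t)}\le2^{-j}\sqrt{\varepsilon\psi(s,t)} .$$
Let $\Pi_J$ be the partition of $S$ according to the signs of $Z^1,\dots,Z^J$. Let $\Pi$ be the partition according to all the signs. These random partitions have invariant laws. For finite $F\subset S$ and $J\geq0$,
$$\mathbb P(\Pi|_F\ne\Pi_J|_F)\le2^{-J}\sqrt\varepsilon\sum_{s,t\in F}\sqrt{\psi(s,t)}. \tag{2}$$

Let $\mu_B$ be the marginal of $\mu$ on $K^B$, and put
$$\mu_\Pi=\bigotimes_{B\in\Pi}\mu_B,\qquad\mu^\varepsilon=\mathbb E\,\mu_\Pi .$$
Since $g_*\mu_\Pi=\mu_{g\Pi}$, the measure $\mu^\varepsilon$ is invariant. By (2) with $J=0$, a given finite set lies in a single block with probability tending to one as $\varepsilon\to0$. Hence $\mu^\varepsilon\to\mu$.

It remains to show that $\mu^\varepsilon$ is $\psi$-mixing. Let $\psi(o,g_no)\to\infty$. The triangle inequality for $\sqrt\psi$ gives $\psi(s,g_nt)\to\infty$ for all $s,t$. Fix a finite $F$ and an integer $J$. The Gaussian arrays $(Z^j_s)$ and $(Z^j_{g_ns})$, indexed by $j\le J$ and $s\in F$, converge jointly in law to two independent copies of the first array. The same holds for their signs. Therefore:

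- $\Pi_J|_F$ and $(g_n^{-1}\Pi_J)|_F$ are asymptotically independent;
- for $s,t\in F$, the probability that $s$ and $g_nt$ share a block of $\Pi_J$ tends to $2^{-J}$.

Let $J\to\infty$, using (2) and invariance. We find that $\Pi|_F$ and $(g_n^{-1}\Pi)|_F$ are asymptotically independent. Also, with probability tending to one, no block of $\Pi$ meets both $F$ and $g_nF$.

Suppose that $f,h\in C(K^S)$ depend only on the coordinates in $F$. On the last event,
$$\mu_\Pi(f\cdot g_nh)=\mu_\Pi(f)\,\mu_{g_n^{-1}\Pi}(h).$$
The two factors are fixed functions of $\Pi|_F$ and $(g_n^{-1}\Pi)|_F$ respectively. Taking expectations gives $\mu^\varepsilon(f\cdot g_nh)\to\mu^\varepsilon(f)\mu^\varepsilon(h)$. Functions of finitely many coordinates are dense, so the proof is complete. ∎

## 4. Proof of Theorem B

**2 ⇔ 3.** The signed measures annihilating $\mathcal D$ are exactly the invariant ones, and their positive and negative parts are invariant. By Hahn–Banach,
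$$\operatorname{dist}(f,\mathcal D)=\max\{|\mu(f)|:\mu\in M_G(\{0,1\}^S)\}.$$
Since $m_F\cdot gm_F=m_{F\cup gF}$, the inequality in 3 says that
$$|\langle m_F,\ pm_F-h(pm_F)\rangle_{L^2(\mu)}|\le\varepsilon\quad\text{for all }h\text{ and all invariant }\mu. \tag{3}$$

The left side is at most $2\|pm_F-P_\mu m_F\|$. So 2 implies 3 by Lemma 2.2(b). Conversely, taking convex combinations over $h$ in (3) and passing to the limit gives
$$\big|\mu(m_F\cdot pm_F)-\|P_\mu m_F\|^2\big|\le\varepsilon\quad\text{for all invariant }\mu .$$
Thus $\mu\mapsto\|P_\mu m_F\|^2$ is continuous for each $F$, and Lemma 2.2(c) gives 2.

**1 ⇒ 2.** This is Lemma 2.3(a).

**2 ⇒ 1.** Let $(u_i)_{i\ge1}$ be dense in $C(K,[0,1])$, and put
$$k(a,a')=\sum_i2^{-i}u_i(a)u_i(a')\in[0,1].$$
Fix $\nu\in M_G(K^S)$. Given $x\in K^S$, sample $y\sim\nu$. Then sample $z\in\{0,1\}^S$ with conditionally independent coordinates satisfying $\mathbb P(z_s=1\mid y)=k(x_s,y_s)$. The formula $(\Theta f)(x)=\mathbb Ef(z)$ defines an equivariant Markov operator, and
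$$f_{F,\nu}(x):=(\Theta m_F)(x)=\int\prod_{s\in F}k(x_s,y_s)\,d\nu(y)$$
is continuous in $x$.

For each $\rho\in M_G(K^S)$, the measure $\rho\circ\Theta$ on $\{0,1\}^S$ is invariant. By Jensen's inequality, $\Theta$ extends to an equivariant contraction $L^2(\rho\circ\Theta)\to L^2(\rho)$. Such a map does not increase the distance to the invariant functions. By Lemma 2.2, $m_F$ is uniformly averageable. Hence so is $f_{F,\nu}$.

Let $\mu$ be a limit of ergodic measures on $K^S$. By continuity, $\|P_\mu f_{F,\nu}\|^2=\mu(f_{F,\nu})^2$. Thus $P_\mu f_{F,\nu}$ is constant, for all $F$ and $\nu$.

Suppose that $\mu=\frac12(\mu'+\mu'')$ with $\mu',\mu''$ invariant. The signed measure $\sigma=\mu'-\mu''$ has a bounded invariant density of mean zero with respect to $\mu$. Hence $\sigma(f_{F,\nu})=0$. Apply this with $\nu=\mu'$ and $\nu=\mu''$, and subtract:
$$0=\iint\prod_{s\in F}k(x_s,y_s)\,d\sigma(x)\,d\sigma(y)=\sum_{(i_s)\in\mathbb N^F}2^{-\sum_si_s}\Big(\int\prod_{s\in F}u_{i_s}(x_s)\,d\sigma(x)\Big)^2 .$$
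Every integral on the right therefore vanishes. As $F$ varies, the integrands have dense span in $C(K^S)$, so $\sigma=0$. Thus $\mu$ is extreme. ∎

## 5. Proof of Theorem C

In this section $G$ is a closed subgroup of $\mathrm{Sym}(\mathbb N)$. Let $\mathcal R$ be the class of its continuous unitary representations without nonzero invariant vectors. For an open subgroup $V$, consider the condition
$$\inf_{p\in\mathrm{Prob}_f(G)}\ \sup_{\pi\in\mathcal R}\|\pi(p)P_V\|=0. \tag{$\mathrm U_V$}$$
We show that the Bauer property on $G/V$ implies $(\mathrm U_V)$, and that these conditions together imply (T).

**Lemma 5.1.** *If $M_G(K^{G/V})$ is Bauer, then $(\mathrm U_V)$ holds.*

*Proof.* By Theorem B we may take $K=[-\infty,\infty]$. Let $Z$ be the coordinate function at the coset $V$. Given $\varepsilon>0$, let $f$ be the truncation of $Z$ to $[-R,R]$. Choose $R$ so that $\|Z-f\|_2\le\varepsilon$ whenever $Z$ is standard Gaussian. By Lemma 2.2, some $p$ satisfies $\|pf-P_\mu f\|\le\varepsilon$ for all invariant $\mu$.

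Let $\pi\in\mathcal R$, and let $\xi$ be a $V$-fixed unit vector. Let $\gamma$ be the law of the centred Gaussian field on $G/V$ with covariance $\operatorname{Re}\langle\pi(g)\xi,\pi(h)\xi\rangle$. This law is invariant, and $\|qZ\|_{L^2(\gamma)}=\|\pi(q)\xi\|$ for every $q\in\mathrm{Prob}_f(G)$. Taking the infimum over $q$ gives $P_\gamma Z=0$. The operator $p-P_\gamma=p(1-P_\gamma)$ is a contraction, so
$$\|\pi(p)\xi\|=\|(p-P_\gamma)Z\|\le\|(p-P_\gamma)f\|+\|Z-f\|\le2\varepsilon .$$
The measure $p$ does not depend on $\pi$ or $\xi$. ∎

Let $\mathcal P(V)$ be the set of functions $\varphi(g)=\langle\pi(g)\xi,\xi\rangle$, where $\pi\in\mathcal R$ and $\xi$ is $V$-fixed with $\|\xi\|\le1$.

**Lemma 5.2.** *If $(\mathrm U_V)$ holds, then $\mathcal P(V)$ is convex and compact for pointwise convergence.*

*Proof.* Direct sums give convexity. By Tychonoff's theorem it remains to prove closedness.

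A pointwise limit $\varphi$ of elements of $\mathcal P(V)$ is positive definite and $V$-bi-invariant, hence continuous. Its GNS representation $\pi$ has a $V$-fixed cyclic vector $\xi$ of norm at most one. Choose $p$ for which the supremum in $(\mathrm U_V)$ is at most $\varepsilon$. Passing to the limit in a finite sum gives
$$\|P_G\xi\|^2\le\|\pi(p)\xi\|^2=\sum_{g,h}p(g)p(h)\varphi(h^{-1}g)\le\varepsilon^2 .$$
So $P_G\xi=0$. Since $\xi$ is cyclic, $\pi\in\mathcal R$. ∎

Each condition $(\mathrm U_V)$ supplies a finite set that works for $V$-fixed vectors. Property (T) needs one compact set that works for all vectors, and compactness requires control of both $g$ and $g^{-1}$. We obtain it by a back-and-forth construction on weighted families of cosets. A different back-and-forth produces Kazhdan sets for oligomorphic groups in [ET].

An *open coset* is a set $C=gV$ with $V$ an open subgroup. Put $\pi[C]=\pi(g)P_V$, which depends only on $C$. The inverse $C^{-1}=g^{-1}(gVg^{-1})$ is also an open coset, and $\pi[C^{-1}]=\pi[C]^*$. By Alaoglu–Birkhoff,
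$$\pi[C]\xi\in\overline{\operatorname{conv}}\,\{\pi(c)\xi:c\in C\}. \tag{4}$$

A *mixture* is a finite family $\alpha=(w_i,C_i)_i$ of open cosets with positive weights summing to one. The cosets may overlap, and they may be cosets of different subgroups. Put
$$\|\alpha\|=\sup_{\pi\in\mathcal R}\Big\|\sum_iw_i\,\pi[C_i]\Big\| .$$
A mixture $\beta$ *refines* $\alpha$ if every coset of $\beta$ lies in a coset of $\alpha$, and every coset of $\alpha$ contains a coset of $\beta$.

**Lemma 5.3.** *Assume $(\mathrm U_V)$ for all open $V$. Let $\alpha$ be a mixture, $W$ an open subgroup, and $\delta>0$. Then $\alpha$ has a refinement $\beta$ with $\|\beta\|\le\|\alpha\|+\delta$, each of whose cosets lies in a left coset of $W$. The same holds with right cosets of $W$.*

*Proof.* Write $C_i=g_iV_i$, and put $U=W\cap\bigcap_iV_i$. Let $\mathbf p=(p_i)\in\prod_i\mathrm{Prob}_f(C_i)$, and let $\varphi\in\mathcal P(U)$ be represented by $(\pi,\xi)$. Define
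$$\Phi(\mathbf p,\varphi)=\Big\|\sum_iw_i\,\pi(p_i)\xi\Big\|^2 .$$
This is convex in $\mathbf p$. For fixed $\mathbf p$, it is a linear combination of finitely many values of $\varphi$. By (4),
$$\inf_{\mathbf p}\Phi(\mathbf p,\varphi)\le\Big\|\sum_iw_i\,\pi[C_i]\xi\Big\|^2\le\|\alpha\|^2 .$$
Lemmas 5.2 and 2.1 now give a single $\mathbf p$ such that
$$\Big\|\sum_iw_i\,\pi(p_i)P_U\Big\|\le\|\alpha\|+\delta\qquad\text{for all }\pi\in\mathcal R. \tag{5}$$

Let $\beta$ consist of the cosets $cU$, with weights $w_ip_i(c)$, for all $i$ and all $c\in\operatorname{supp}p_i$. We have $cU\subset C_i\cap cW$, and (5) says that $\|\beta\|\le\|\alpha\|+\delta$.

Inverting all the cosets of a mixture replaces its operator by the adjoint, and so preserves its norm. For the right-coset version, invert $\alpha$, apply the left-coset version, and invert again. ∎

**Proposition 5.4.** *If $(\mathrm U_V)$ holds for every open subgroup $V$, then $G$ has property (T).*

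*Proof.* Let $W_n$ be the pointwise stabilizer of $\{1,\dots,n\}$. Start with the mixture $\alpha_0$ consisting of the single coset $G$. It has norm zero.

Obtain $\alpha_n$ from $\alpha_{n-1}$ by applying the two versions of Lemma 5.3 in turn, with $W=W_n$ and $\delta=2^{-n-2}$. Then $\alpha_n$ refines $\alpha_{n-1}$, and $\|\alpha_n\|\le\frac12$. Moreover,
$$\text{on each coset of }\alpha_n,\text{ the values }g(j)\text{ and }g^{-1}(j)\text{ are constant for all }j\le n. \tag{6}$$

Let $Q_n$ be the union of the cosets of $\alpha_n$, and let $Q=\bigcap_nQ_n$. This set is closed. By (6), for each $j$ the values $q(j)$ and $q^{-1}(j)$, $q\in Q$, lie in a finite set. So every sequence in $Q$ has a subsequence that converges pointwise together with its inverses. The limit is a permutation, and hence belongs to $Q$. Thus $Q$ is compact.

Every coset of $\alpha_n$ meets $Q$. Indeed, it begins a decreasing chain of cosets of $\alpha_n,\alpha_{n+1},\dots$. Choose one element from each. By (6), these elements converge to a permutation, which lies in every coset of the chain.

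Now let $\pi\in\mathcal R$, and let $\xi$ be a unit vector. By continuity, $\eta_n:=\|\xi-P_{W_n}\xi\|\to0$. Write the cosets of $\alpha_n$ as $q_iV_i$, with $q_i\in Q$ and weights $w_i$. By (6), $V_i\le W_n$, so $\|\xi-P_{V_i}\xi\|\le\eta_n$. Therefore
$$\Big\|\sum_iw_i\,\pi(q_i)\xi\Big\|\le\|\alpha_n\|+\eta_n\le\tfrac12+\eta_n .$$
It follows that $\max_{q\in Q}\|\pi(q)\xi-\xi\|\ge\frac12-\eta_n$. Letting $n\to\infty$ shows that $(Q,\frac12)$ witnesses (T). ∎

**Proof of Theorem C.** *Part 1.* Lemma 5.1 and Proposition 5.4 give the "if" direction.

The other direction is the known argument of [GW, ET]; see also [Iba, §3]. If $(Q,\varepsilon)$ witnesses (T), then $\mu$ is ergodic exactly when
$$\varepsilon\|f-\mu(f)\|_{L^2(\mu)}\le\max_{q\in Q}\|qf-f\|_{L^2(\mu)}$$
for all continuous $f$ depending on finitely many coordinates. Each set $Qf$ is finite, so this is a closed condition on $\mu$.

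*Part 2.* Suppose that $M_G(K^{G/V})$ is Poulsen. Take $\psi(s,t)=\|b(s)-b(t)\|^2$ from Theorem A. The isometries $b(s)\mapsto b(gs)$ extend to an affine isometric action on the closed affine span of $b(G/V)$. This action is continuous because point stabilizers are open, and its orbits are unbounded. So (FH) fails.

Conversely, take a continuous affine isometric action without a fixed point. All its orbits are unbounded. By continuity, some open subgroup $V_2$ has a bounded orbit, and so fixes a point $z$. For every open $V\le V_2$, the map $b(gV)=gz$ gives a kernel as in Theorem A(3). Hence $M_G(K^{G/V})$ is Poulsen.

*Part 3.* If $G$ has (T), take $V_0=G$. If $G$ fails (FH), take $V_0=V_2$. In the remaining case, Proposition 5.4 gives an open $V_0$ for which $(\mathrm U_{V_0})$ fails. For open $V\le V_0$ we have $P_{V_0}=P_VP_{V_0}$, so $(\mathrm U_V)$ fails too. The simplex is then not Bauer by Lemma 5.1, and not Poulsen by part 2. ∎

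**Remark.** Theorem A explains why relative property (T) forces a dichotomy, as in [Iba]. Let $H$ be an open subgroup with relative (T), in the form that almost invariant unit vectors are close to $H$-fixed vectors. If $G$ fails (T), there are $H$-fixed unit vectors $\xi_n$ in representations $\pi_n\in\mathcal R$ such that
$$\psi_n(gH,hH)=\|\pi_n(g)\xi_n-\pi_n(h)\xi_n\|^2\to0$$
pointwise. Also $\sup_g\psi_n(H,gH)\ge1$, by Alaoglu–Birkhoff. The summation in Section 3 then shows that $M_G(K^{G/H})$ is Poulsen.

## 6. Proof of Theorem D

### The group

Let $A=\mathbb F_2^{\oplus\mathbb N}$ with the discrete topology, and let $\Omega=\{0,1\}^{\mathbb N}$. Let $N=C(\Omega,A)$ be the additive group of continuous functions. Each such function depends on finitely many coordinates.

The group $\Sigma$ of finitely supported permutations of $\mathbb N$ acts on $\Omega$ by permuting coordinates. It acts on functions by $\sigma f=f\circ\sigma^{-1}$. Put
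$$\Gamma=N\rtimes\Sigma .$$
This is the increasing union of the finite groups $C(\{0,1\}^n,\mathbb F_2^n)\rtimes\mathrm{Sym}(n)$, so it is countable and locally finite.

For a two-element set $e=\{i,j\}\subset\mathbb N$, let $D_e=\{\omega:\omega_i\ne\omega_j\}$. Define
$$S=\{(e,u):\ e\subset\mathbb N,\ |e|=2,\ u\in C(D_e,A)\},$$
with the action
$$f\cdot(e,u)=(e,\,u+f|_{D_e}),\qquad\sigma\cdot(e,u)=(\sigma e,\sigma u).$$
The set $S$ is countably infinite, and the action is transitive. It is faithful because $\Sigma$ acts faithfully on pairs and $\bigcup_eD_e$ is dense in $\Omega$. Let $G$ be the closure of $\Gamma$ in $\mathrm{Sym}(S)$.

### Every isometric action has bounded orbits

Let $G$ act continuously by isometries on a metric space. Fix a point $z$, and put $\ell(g)=d(z,gz)$. This function is continuous, symmetric and subadditive. It is at most $1$ on the pointwise stabilizer of some finite $F\subset S$.

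Choose $n\ge2$ such that, for every $(e,u)\in F$, we have $e\subset[n]=\{1,\dots,n\}$ and $u$ depends only on the first $n$ coordinates. For finite $I\subset\mathbb N$, let $U_I$ be the clopen set of sequences that are constant on $I$. The following two subgroups fix $F$ pointwise:
$$\Sigma_n=\{\sigma\in\Sigma:\sigma|_{[n]}=\mathrm{id}\},\qquad N_n=\{f\in N:f=0\text{ outside }U_{[n]}\}.$$
For $N_n$, this holds because $D_e\cap U_{[n]}=\emptyset$ when $e\subset[n]$. Thus $\ell\le1$ on both subgroups.

The group $\Sigma_n$ has finitely many orbits on injective $n$-tuples, so it has finitely many double cosets in $\Sigma$. Hence $\ell$ is bounded on $\Sigma$, say by $L$.

Among any $2n-1$ bits, some $n$ are equal. So the sets $U_I$, with $I\subset[2n-1]$ and $|I|=n$, cover $\Omega$. Refine this cover to a clopen partition. Every $f\in N$ is then a sum of $\binom{2n-1}{n}$ functions, each supported in one $U_I$. Each summand lies in a $\Sigma$-conjugate of $N_n$. Therefore
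$$\ell(f)\le\binom{2n-1}{n}(2L+1).$$

So $\ell$ is bounded on $\Gamma$, and by density on $G$. In particular, $G$ has (FH). By Theorem C(2), none of the simplices $M_\Gamma(K^O)$ is Poulsen.

### The ergodic measures do not form a closed set

For $a\in A$ put $\chi_k(a)=(-1)^{a_k}$. Give $\Omega\times\{\pm1\}$ the uniform product measure. For each $k$, let $\Gamma$ act on this space by
$$f\cdot(\omega,\eta)=\big(\omega,\ \eta\,\chi_k(f(\omega))\big),\qquad\sigma\cdot(\omega,\eta)=(\sigma\omega,\eta).$$
This action preserves the measure. It is ergodic: a suitable constant function $f$ flips $\eta$, and $\Sigma$ is ergodic on $\Omega$ by the Hewitt–Savage law.

Define $\theta_k:\Omega\times\{\pm1\}\to\{-1,0,1\}^S$ by
$$\theta_k(\omega,\eta)_{(e,u)}=\begin{cases}\eta\,\chi_k(u(\omega))&\text{if }\omega\in D_e,\\0&\text{otherwise.}\end{cases}$$
Substituting the formulas for $f$ and $\sigma$ shows that $\theta_k$ is equivariant for the $k$th action. Its law $\mu_k$ is therefore invariant and ergodic.

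Each $u$ has finite range, so $\chi_k\circ u\equiv1$ for all large $k$. It follows that
$$\mu_k\longrightarrow\tfrac12(\mu_++\mu_-),$$
where $\mu_\pm$ is the law of the configuration $x_{(e,u)}=\pm\mathbf 1_{D_e}(\omega)$. The measures $\mu_+$ and $\mu_-$ are invariant and distinct, so the limit is not ergodic.

Thus $M_\Gamma(\{-1,0,1\}^S)$ is not Bauer, and $G$ fails (T) by Theorem C(1). By Theorem B, $M_\Gamma(K^S)$ is not Bauer for any $K$.

Finally, each orbit $O\subset S^n$ maps equivariantly onto $S$ by its first coordinate. So $K^S$ embeds in $K^O$ as a closed invariant set. By Lemma 2.3(a), $M_\Gamma(K^O)$ is not Bauer. ∎

## 7. The passage to tuples is necessary

Each of the following groups is closed, transitive, and fails (FH). Its simplex is therefore Poulsen on orbits of long enough tuples. In none of the examples is it Poulsen on the original set.

**Example 7.1 (a small example of "neither").** Let $G=\mathbb Z^2\rtimes\mathbb Z/2$ act on $\mathbb Z\sqcup\mathbb Z$, translating the two copies independently and exchanging them. An invariant Hilbert kernel is constant on pairs from different copies, so it is bounded by the triangle inequality. Hence the simplex is not Poulsen.

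Choose shift-ergodic measures $\nu_n\to\nu=\frac12(\delta_{\mathbf0}+\delta_{\mathbf1})$ on $\{0,1\}^{\mathbb Z}$. The measures $\nu_n\otimes\nu_n$ are $G$-ergodic, but their limit $\nu\otimes\nu$ is not. Hence the simplex is not Bauer.

**Example 7.2 (a 3-transitive example of "neither").** Let $T$ be the shift on $W=\mathbb F_2^{\oplus\mathbb Z}$. Finite-dimensional $\mathbb F_2$-spaces equipped with an alternating trilinear map to $W$ form a Fraïssé class. To amalgamate, extend a basis of the common subspace on both sides, and assign zero to the mixed basis triples.

Let $(E,\beta)$ be the limit. Let $G$ be the group of affine bijections $x\mapsto Lx+v$ of $E$ such that $\beta(La,Lb,Lc)=T^n\beta(a,b,c)$ identically, for some $n\in\mathbb Z$. Uniqueness of the limit gives $(E,T\beta)\cong(E,\beta)$, so $n$ defines a continuous surjection $G\to\mathbb Z$.

Three distinct points of $E$ are affinely independent, and $\beta$ vanishes on two-dimensional subspaces. By homogeneity, $G$ is 3-transitive. Invariant kernels are therefore bounded, and the simplex is not Poulsen.

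Let $X\subset\mathbb F_2^E$ be the compact group of functions whose fourth differences vanish. The third difference $\partial q(a,b,c)=\Delta_a\Delta_b\Delta_cq$ defines a continuous equivariant homomorphism from $X$ to the alternating trilinear forms on $E$. It is onto: in a basis $(e_i)$, the form $\tau$ is the image of
$$q(x)=\sum_{i<j<k}\tau(e_i,e_j,e_k)\,x_ix_jx_k .$$
The set $Z=\{\lambda\circ\beta:\lambda\in\mathrm{Hom}(W,\mathbb F_2)\}$ is a copy of $\mathbb F_2^{\mathbb Z}$ on which $G$ acts by shifts. Every invariant measure on $Z$ lifts to an invariant measure on $\partial^{-1}Z$, using Haar measure on the cosets of $\ker\partial$.

If $M_G(\mathbb F_2^E)$ were Bauer, Lemma 2.3 would make $M_{\mathbb Z}(\mathbb F_2^{\mathbb Z})$ Bauer. But the latter is Poulsen.

**Example 7.3 (Bauer without (T) or (FH)).** Let $S$ be the Fraïssé limit of the finite complete graphs with edges coloured by $\mathbb Z$. Let $G$ consist of the permutations that add a constant to all colours. This group is 2-transitive and maps continuously onto $\mathbb Z$.

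Let $\mu\in M_G(\{0,1\}^S)$, let $F$ be finite, and let $s,t\notin F$. Choose distinct points $s_1,t_1,s_2,t_2,\dots$ outside $F$, with each $s_i$ coloured towards $F$ as $s$ is, and each $t_i$ as $t$ is. By 2-transitivity, the functions $x_{s_i}-x_{t_i}$ are pairwise orthogonal. By homogeneity,
$$\mu(m_{F\cup\{s\}})-\mu(m_{F\cup\{t\}})=\Big\langle m_F,\ \frac1n\sum_{i\le n}(x_{s_i}-x_{t_i})\Big\rangle\longrightarrow0 .$$
So $\mu(m_F)$ depends only on $|F|$, which means that $\mu$ is exchangeable. By de Finetti's theorem and Theorem B, $M_G(K^S)$ is Bauer for every $K$.
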